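\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,shuffle,hyperref}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Co}{Cor}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Qb}{\mathbf{Q}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mf}{\mathfrak{M}}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\title[The depth conjecture in weight 12 and depth 6]{Degenerations of polygonal functional equations and Goncharov's depth conjecture in weight 12 and depth 6}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that $\Li_{6;1,1,1,1,1,1}$ satisfies the five term relation in each argument, modulo products and functions of depth at most 5. This proves Goncharov's depth conjecture in weight 12 and depth 6. The proof combines degenerations of the polygonal functional equation $\Qb_{12}$ with B\'ezout's theorem, and uses no computer calculation.
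\end{abstract}
\maketitle

\section{Introduction}
Following the work of Goncharov and Rudenko \cite{GR} in weight 4, Charlton, Gangl and Radchenko \cite{CGR} found functional equations $\Qb_n$ of polygonal type for $n=5,6,7$. They used them to lower the depth of individual multiple polylogarithms, and suggested that specializations might also give the `conditional' reductions predicted by Goncharov's depth conjecture \cite[Conjecture 7.6]{Go}. Rudenko \cite{Ru} proved that depth $\lfloor n/2\rfloor$ always suffices in weight $n$, and Matveiakin and Rudenko \cite{MR} constructed $\Qb_n$ for every $n$.

The first conditional statement says that in weight $2k$ the function $\Li_{k;1,\dots,1}$ satisfies the five term relation in each of its $k$ arguments modulo lower depth. For $k=2$ this is due to Gangl \cite{Ga}. For $k=3$ it was proved in \cite{MR} assuming the anharmonic symmetries, which Charlton \cite{Ch} then established. We have not found a higher case in the literature. The surjectivity half of the depth conjecture is known in all weights over quadratically closed fields \cite{CGRR}.

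We prove the case $k=6$. The argument also covers the easier cases $k=4,5$, but we have not been able to treat all $k$. As in \cite{Ch}, we must show that the function drops in depth when an argument equals 1, and we do so by descending induction on the number of such arguments. Weight 12 is the first weight in which the terms with two arguments equal to 1 survive our general vanishing result (Proposition~\ref{prop:pencil}).

Degenerating polygonal identities is the method of \cite{GR,CGR,MR,Ch}, and the relations \eqref{eq:T} and \eqref{eq:R} below are of the kind that Charlton found in weight 6. We combine them with the observation that Rudenko's depth bound forces a generating polynomial of correlators to vanish to high order at the vertices of a cube. For depth reductions of Nielsen polylogarithms, where all but one of the arguments equal 1, see \cite{CGRN}.

\section{The functional equation $\Qb_{2k}$ and its degenerations}\label{sec:not}
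Let $F$ be a field of characteristic 0. Let $\Lc_\bullet(F)$ be the Lie coalgebra of multiple polylogarithms modulo products of \cite[\S2]{MR}, with depth filtration $\mathcal D_\bullet$ and truncated cobracket $\overline\Delta$. Put $[a,b,c,d]=\frac{(a-b)(c-d)}{(b-c)(d-a)}$.

\begin{Thm}\label{thm:main}
Let $k=6$ (or $k=4,5$). For $x_2,\dots,x_k\in F^\times$ and distinct $w_0,\dots,w_4\in\mathbb P^1(F)$ the sum
\[\sum_{i=0}^4(-1)^i\Li_{k;1,\dots,1}([w_0,\dots,\widehat{w_i},\dots,w_4],x_2,\dots,x_k)\]
has depth at most $k-1$, and the same holds in each of the other arguments. The map
\[\overline\Delta^{[k-1]}\colon\Lc_{2k}(F)/\mathcal D_{k-1}\Lc_{2k}(F)\longrightarrow\operatorname{CoLie}_k(\Lc_2(F))\]
is an isomorphism.
\end{Thm}

For now let $k\ge3$ be arbitrary. All identities take place in $V=\Lc_{2k}/\mathcal D_{k-1}\Lc_{2k}$. We prove them for independent variables adjoined to $F$; the general case follows by specialization, which respects depth. An exponent on an entry of a sequence denotes repetition. We write
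\[\sigma(x)=1-x,\qquad\theta(x)=x/(x-1),\qquad\rho(x)=1-1/x,\]
and, in terms of correlators,
\[f(x_1,\dots,x_k)=\Co(0^k,y_0,\dots,y_k),\qquad x_i=y_{i-1}/y_i.\]
We extend $f$ multilinearly to formal combinations of arguments. Let $N_r\subset V$ be spanned by the values of $f$ with at least $r$ arguments equal to 1.

\subsection{Known results}
Statements (A)--(D) are taken from \cite{Ru}, \cite[\S\S2--4]{MR} and \cite[\S\S2--3]{Ch}.

\smallskip
(A) Correlators of weight $2k$ are invariant under cyclic shifts and affine maps, and change sign under reversal. In particular $\Co(a^i,b^j)=0$. Those with more than $k$ entries equal to 0 vanish in $V$.

\smallskip
(B) In $V$ we have $f=\pm\Li_{k;1,\dots,1}$, and these elements span $V$. The function $f$ vanishes on shuffle products, satisfies $f(x_1^{-1},\dots,x_k^{-1})=(-1)^kf(x_1,\dots,x_k)$, and specializes to 0 if an argument tends to $0$ or $\infty$. Moreover $\overline\Delta^{[k-1]}f=\pm\Li_2(x_1)\otimes\dots\otimes\Li_2(x_k)$, and $\Lc_2$ is presented by the five term relation.

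\smallskip
Let $\Gamma$ be a tree with oriented edges and $k$ vertices labeled in $F^\times$, and choose a root. Define $f(\Gamma)$ as the sum of $f$ over all orderings of the vertices that increase away from the root, with a factor $-1$ for each edge pointing towards the root. By the shuffle relations this does not depend on the root. For example,
\begin{equation}\label{eq:root}
f(x_1,\dots,x_k)=(-1)^{i-1}f\bigl(x_i,(x_{i-1},\dots,x_1)\shuffle(x_{i+1},\dots,x_k)\bigr).
\end{equation}

A \emph{word} $w=(w_0,\dots,w_{2j+1})$ is a polygon with vertices labeled in $\mathbb P^1(F)$ and colored alternately. Unless we say otherwise, $w_0$ is black. For non-commuting symbols $X_a$ put $g_a=1-X_a$ and $g_\infty=1$. Define
\[c(w)=\Co(g_{w_0}g_{w_1}^{-1}\cdots g_{w_{2j}}g_{w_{2j+1}}^{-1}),\]
where $\Co$ sends $X_{a_0}\cdots X_{a_{2k}}$ to $\Co(a_0,\dots,a_{2k})$ and kills all other degrees. Up to sign, this is the symmetrized quadrangular polylogarithm. Equal neighbors in $w$ cancel.

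Each quadrangulation of $w$ has a dual tree. A quadrangle is labeled by its cross-ratio, read from a black vertex. An edge points away from the quadrangle in which the common side runs from black to white.

\smallskip
(C) (The quadrangulation formula \cite[Theorem 1.2]{Ru}, modulo lower depth.) If $w$ has length at most $2k$, then $c(w)=0$. If it has length $2k+2$, then up to a sign depending only on $k$, the element $c(w)$ equals
\[Q(w)=\sum_{\Gamma}f(\Gamma),\]
summed over the dual trees of all quadrangulations. By (B), exchanging the colors changes the sign of $Q$.

\smallskip
(D) (The equation $\Qb_{2k}$, \cite[(1.6)]{MR}.) We have $\sum_{i=0}^{2k+2}(-1)^iQ(w_0,\dots,\widehat{w_i},\dots,w_{2k+2})=0$.

\smallskip
Both (C) and (D) persist for repeated or infinite $w_i$. To see this, specialize one point at a time. That point fills a single block of each correlator, and $\Co(a^i,b^j)=0$, so $c(w)$ specializes by plain substitution. If neighbors in $w$ are distinct, the quadrangulations using a diagonal with equal ends drop out, because an outermost such diagonal bounds a quadrangle with cross-ratio $0$ or $\infty$. In the remaining ones, a quadrangle has label 1 exactly when two opposite vertices coincide.

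\begin{Lem}\label{lem:ones}
Suppose neighbors in $w$ are distinct. In $Q(w)$ one may discard all quadrangulations containing a quadrangle $(p,a,p,b)$ with $a\ne b$, provided that each quadrangle $(p,q,p,q)$ is given an extra factor $-1$.
\end{Lem}
\begin{proof}
Functions on colored words with distinct neighbors form a Lie algebra under
\[[A,B](w)=\sum\bigl(A(w')B(w'')-B(w')A(w'')\bigr),\]
summed over the cuts of $w$ into two such words, the cut running from black to white in $w'$. A linear functional on $V$, composed with $f$, is a Lie polynomial in the finitely many labels that occur. Its value on a tree is computed by cutting edges recursively (this is the pairing of \cite{SW}). So its value on $Q(w)$ is the value at $w$ of the same Lie polynomial in the functions $H_x$, where $H_x$ is the indicator function of the quadrangles labeled $x$.

We have $H_1=\nu-\mu$, where $\nu$ counts the coinciding opposite pairs of a quadrangle and $\mu$ is the indicator function of the quadrangles $(p,q,p,q)$. It suffices to show that $\nu$ commutes with every function $H$ supported on quadrangles. In a hexagon $(p,a,p,b,c,d)$ the pair $(p,p)$ contributes to $[\nu,H]$ through $(p,a,p,b)$ and through $(d,p,a,p)$. In both cases the other quadrangle is $(p,b,c,d)$, and the two cuts have opposite orientations. Hence the contributions cancel.
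\end{proof}

\subsection{Ladders}
Let $\Gamma$ be a labeled oriented tree with at most $k$ vertices, with a weight $s_v$ at each vertex. Attach to each $v$ an outgoing path of $j_v$ vertices labeled 1, so as to get $k$ vertices in total. Let $f(\Gamma\mid s)$ be the sum of $f$ over the resulting trees, with coefficients $\prod s_v^{j_v}$.

A \emph{ladder} is a word of length $2k+2$ made of a \emph{path} followed by a \emph{zigzag} $\dots,0,\infty,0,\infty,\dots$ of length at least 2. The path consists of independent variables $y_0,\dots,y_m$, with at most one \emph{inserted} letter $0$ or $\infty$ between any two consecutive ones. From now on $r=k-m$. An edge of the path is \emph{free} if neither end is inserted. A quadrangle is a \emph{step} if it has two vertices on the path, and a \emph{cap} if it has three or four. A step \emph{spans} the edges of the path between its two path vertices.

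\begin{Lem}\label{lem:ladder}
For a ladder $w$ we have $Q(w)\in N_r$, and $Q(w)\equiv\sum f(\Gamma\mid s)\pmod{N_{r+1}}$. The sum is over the dissections into steps and caps of $w$, with its zigzag shortened by a suitable even number of letters, such that no step contains an inserted letter and spanning is a bijection between steps and free edges. A cap has weight $0$. A step has weight $-1$ if its side on the path runs from black to white, and weight $+1$ otherwise.
\end{Lem}
\begin{proof}
First treat the inserted letters as variables and apply Lemma~\ref{lem:ones}. Quadrangles with exactly three vertices on the zigzag disappear. Those with four fill polygons attached to the zigzag sides of the steps.

Put $\epsilon=1$ if such a side runs from black to white in the step, and $\epsilon=-1$ otherwise. Encode a path of $j$ ones by $X^j/j!$, and let $G_\epsilon(X)$ be the total contribution of all quadrangulated polygons attached to that side. Removing the first quadrangle gives $G_\epsilon'=-\epsilon G_\epsilon^2G_{-\epsilon}$ with $G_\epsilon(0)=1$. Hence $G_\epsilon=e^{-\epsilon X}$, which gives the stated weights.

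Now specialize the inserted letters. Suppose there are $J$ of them, and that a dissection has $n$ steps and $e$ caps. Counting the edges of the path gives $m+J=n+2e$. Let $n'$ steps contain an inserted letter; their labels become $0$, $1$ or $\infty$. Any other step spans an odd number of edges, of which an even number are not free. As there are $m-J$ free edges, we get $n-n'\le m-J$. So in a non-zero term the number of labels different from 1 is at most
\[n-n'+e\le m-n'/2.\]
It can equal $m$ only if $n'=0$ and $n=m-J$.
\end{proof}

Normalize $y_2=1$ and write $u=y_0$, $v=y_1$. Fix the part $y_2,y_3,\dots,y_m$ of the path, with no letter inserted before $y_3$. For $\{z,z'\}=\{0,\infty\}$ and $I\in\{0,\infty\}$ consider the ladders
\[W_z=(u,v,1,y_3,\dots,y_m,\dots,z',z,z'),\qquad W_{z,I}=(u,I,v,1,y_3,\dots,y_m,\dots,z',z),\]
both colored so that $v$ is black. Both edges at $y_2$ are free, so every dissection in Lemma~\ref{lem:ladder} contains a diagonal $(1,z')$ that cuts off a hexagon. The rest of the polygon is the same for $W_z$ and $W_{z,I}$.

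Let $\Lambda_z(a,b\mid s)$ be the sum of the values of the trees obtained by attaching the dissections of this rest to the second vertex of $a\to b$, where $a$ has weight $s$ and $b$ has weight $-1$. Put $b_0=\rho$ and $b_\infty=\sigma$. Modulo $N_{r+1}$ we obtain
\begin{gather}
Q(W_0)=\Lambda_0(\rho^{-1}x_1,\rho x_2\mid1),\qquad Q(W_\infty)=\Lambda_\infty(\theta x_1,\sigma x_2\mid1),\label{eq:W}\\
Q(W_{z,I})=\Lambda_z([u,I,v,z],b_z(v)\mid0)-\Lambda_z([u,I,v,1],b_z(u)\mid0).\label{eq:WI}
\end{gather}
If no letter is inserted after $y_2$, then $\Lambda_z$ comes from a single path $(a,b,x_3',\dots,x_m')$, in which each $x_i'$ is an anharmonic transform of $x_i$.

\subsection{A generating polynomial}
Put
\[P(\tau,t_0,\dots,t_m)=\Co\Bigl(\frac{X_0}{1-\tau X_0}\cdot\frac{X_{y_0}}{1-t_0X_{y_0}}\cdots\frac{X_{y_m}}{1-t_mX_{y_m}}\Bigr).\]
This is homogeneous of degree $k-1+r$. By (A) its degree in $\tau$ is at most $k-1$, and the coefficient of $\tau^{k-1}$ is
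\[p=\sum_{j_0+\dots+j_m=r}f(1^{j_0},x_1,1^{j_1},\dots,x_m,1^{j_m})\,t_0^{j_0}\cdots t_m^{j_m}.\]
Shuffling with the letter 1 shows that $p$ depends only on the differences $s_i=t_i-t_{i-1}$. Setting $t_0=0$ then gives $p=f(x_1\to\dots\to x_m\mid s)$. In particular $p$ satisfies the shuffle relations in the pairs $(x_i,s_i)$.

A point of $\{0,1\}^{m+2}$ colors the cycle $(0,y_0,\dots,y_m)$, with 0 for black and 1 for white.

\begin{Lem}\label{lem:cube}
At a point of $\{0,1\}^{m+2}$ with $2j$ changes of color around the cycle, $P$ vanishes to order at least $j+r-1$. Consider a Taylor coefficient of order exactly $j+r-1$, with exponents $n_i-1$. Modulo $N_{r+1}$ it equals $(-1)^Bc(w)$. Here $w$ is obtained by repeating the $i$-th letter $n_i$ times and separating neighbors of equal color by $\infty$, and $B$ is the sum of the $n_i$ over the black letters.
\end{Lem}
\begin{proof}
The coefficient of $(t-\epsilon)^{n-1}$ in $X/(1-tX)$ is $(1-g)^n$ for $\epsilon=0$ and $(g^{-1}-1)^n$ for $\epsilon=1$. So a Taylor coefficient of order $d$ is $(-1)^Bc(w)$ plus terms in which some letters of $w$ are replaced by $\infty$. The length of $w$ is $2(m+2+d-j)$. This is at most $2k$ if $d<j+r-1$, and then (C) applies.

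If $d=j+r-1$, each additional term either reduces to a shorter word or involves at most $m+1$ different finite letters. These letters occupy disjoint arcs of the polygon, and a quadrangle with four distinct vertices meets at least three arcs. Contracting the arcs shows that a quadrangulation has at most $m-1$ such quadrangles. So these terms lie in $N_{r+1}$.
\end{proof}

\begin{Lem}\label{lem:line}
Let $t\in\{0,1\}^{m+1}$ have exactly $J$ indices with $t_{i-1}=t_i$. If $J<r$, then $p(t)=0$. If $J=r$, insert $\infty$ in the path at these places and color $y_i$ by $t_i$. Let $w_z$ be the ladder with this path in which the zigzag letter $z$ is white. Then
\[Q(w_0)\equiv(-1)^kQ(w_\infty)\equiv\pm p(t)\pmod{N_{r+1}}.\]
\end{Lem}
\begin{proof}
Lemma~\ref{lem:cube} gives orders of vanishing $n_0-1$ and $n_1-1$ for $P(\tau,t)$ at $\tau=0$ and $\tau=1$, whose sum is $k-1+r-J$. If $J<r$, this exceeds the degree in $\tau$. If $J=r$, then $P(\tau,t)=p(t)\tau^{n_0-1}(\tau-1)^{n_1-1}$. Now compare the leading Taylor coefficients at 0 and 1. The relative sign is $(-1)^{n_0+n_1-1}=(-1)^k$.
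\end{proof}

\section{Identities for generic arguments}
In this section we work modulo $N_{r+1}$, where either $r=0$, or $r=1$ and one letter $\infty$ is inserted after $y_3$. Regard $\varphi=Q(W_0)$ as a function of $(x_1,x_2)$. By Lemma~\ref{lem:line} and \eqref{eq:W}, it is a value of $\pm p$, and
\begin{equation}\label{eq:T}
\varphi(x_1,x_2)=\Lambda_0(\rho^{-1}x_1,\rho x_2\mid1)=(-1)^k\Lambda_\infty(\theta x_1,\sigma x_2\mid1).
\end{equation}

Apply (D) to the word $W_{0,I}$ followed by one more letter $\infty$. Deleting an interior letter of the zigzag gives 0. Deleting some $y_i$ gives 0 or a ladder with fewer variables, which lies in $N_{r+1}$. Deleting $I$ or an end of the zigzag gives the left-hand side of
\begin{equation}\label{eq:R}
Q(W_0)+Q(W_{0,I})+(-1)^kQ(W_{\infty,I})=\begin{cases}0,&r=0,\\ \pm Q(W'_{\infty,I}),&r=1,\end{cases}
\end{equation}
where the prime means that no letter is inserted after $y_3$. If the weights 0 in \eqref{eq:WI} are replaced by 1, then by \eqref{eq:T} the left-hand side becomes
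\begin{equation}\label{eq:RI}
\begin{aligned}
R_\infty&=\varphi(x_1,x_2)+\varphi(\sigma x_1,x_2)-Z(a,u)&&\text{for }I=\infty,\\
R_0&=\varphi(x_1,x_2)+\varphi(\theta x_1,x_2)-Z(a/u,u)&&\text{for }I=0.
\end{aligned}
\end{equation}
Here $a=(v-u)/(v-1)$ and $Z(x,y)=\varphi(x,y)+\varphi(1/x,y)$.

\begin{Prop}\label{prop:generic}
If $N_1=0$, then $f$ satisfies the anharmonic symmetries of $\Li_2$ and the five term relation in each argument.
\end{Prop}
\begin{proof}
Take $r=0$. The weights play no role, so $R_\infty=0$ for $\varphi=f(\,\cdot\,,\cdot\,,x_3,\dots,x_k)$. By \eqref{eq:T} and inversion, this family of functions is stable up to sign under the substitutions $(\theta,\sigma)$ and $(\sigma,\theta)$.

Let $e_0,\dots,e_3$ be the sides of the quadrangle $(0,u,v,1)$, so that $\sum e_i=0$. Then $R_\infty=0$ reads
\[\varphi\Bigl(\frac{e_0}{e_0+e_1},-\frac{e_0+e_1}{e_3}\Bigr)+\varphi\Bigl(\frac{e_1}{e_0+e_1},-\frac{e_0+e_1}{e_3}\Bigr)=Z\Bigl(-\frac{e_1}{e_2},-\frac{e_0}{e_3}\Bigr).\]
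The left side is symmetric in $e_0,e_1$ and the right side in $e_1,e_2$. Composing $\varphi$ with $(\sigma,\theta)$ exchanges $e_2$ and $e_3$ on the left. So both sides are symmetric in all four $e_i$, and in particular $Z(x,y)=Z(y,x)$.

Split each argument into its even and odd parts under $x\mapsto1/x$. We have shown that if the first argument is even, then $f$ vanishes unless the second is even, and is then symmetric in these two. Take a sequence with $j\ge1$ even arguments, and sum \eqref{eq:root} over their positions. On the right, the terms starting with $x_i,x_{i+1}$ and with $x_{i+1},x_i$ vanish or cancel. Hence $jf=0$. So $f$ is odd in every argument. Conjugating by $(\sigma,\theta)$ and using \eqref{eq:root} gives all the anharmonic symmetries.

Now apply (D) to $(y_0,\dots,y_{k+1},\dots,\infty,0)$, with a zigzag of length $k+1$, and symmetrize under $x_1\mapsto1/x_1$. Only steps and caps occur. There is no cap if some $y_i$ is deleted, and exactly one if an end of the zigzag is deleted. All terms containing the step on $y_0,y_1$ are odd in $x_1$ and disappear.

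Modulo the symmetries, a step on $y,y'$ has label $[y/y']$ if 0 is white and $-[y/y']$ if 0 is black. The edge orientations of a chain of $n$ steps starting at a black vertex contribute $(-1)^{\lfloor n/2\rfloor}$. Thus the two ends of the zigzag contribute with opposite signs, and the terms with the cap $(y_0,y_1,y_2,y_3)$ cancel. What remains says that
\[\Psi(x_1,x_2)=f\bigl([x_1]+[x_2]-[x_1x_2]-[y_0,y_1,y_2,0]+[y_0,y_1,y_2,\infty],\ x_3,\dots,x_{k+1}\bigr)\]
is odd in $x_1$.

The first argument is the five term combination of $\infty,0,y_0,y_1,y_2$, so $\Psi$ is alternating in these points. The permutation $(y_0\,y_2)(0\,\infty)$ shows that $\Psi$ is symmetric, hence odd in $x_2$ as well. The transposition $(0\,\infty)$ gives $\Psi(1/x_1,1/x_2)=-\Psi(x_1,x_2)$. Therefore $\Psi=0$, and \eqref{eq:root} transfers this to the other arguments.
\end{proof}

\section{Identities with many arguments equal to 1}
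When we treat $P$ as the equation of a curve, we first apply an arbitrary linear functional $V\to\mathbb Q$.

\begin{Prop}\label{prop:pencil}
Let $3r>k$. Partition the cycle $(0,y_0,\dots,y_m)$ into four non-empty classes, with neighbors in different classes. Then $P$ vanishes if the variables of one class are set to 0 and the variables within each other class are set equal.
\end{Prop}
\begin{proof}
We obtain a ternary form of degree $k-1+r$. Its plane contains seven points with coordinates in $\{0,1\}$. Four of them separate one class from the rest, and three separate two classes from the other two. Each edge of the cycle is a change of color at two points of each kind. By Lemma~\ref{lem:cube}, the multiplicities at the two kinds of points add up to at least $m+2+4(r-1)$ and $m+2+3(r-1)$ respectively.

In suitable coordinates the four points are $(1:\pm1:\pm1)$ and the other three are the coordinate points. The quartics
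\[\alpha Y^2Z^2+\beta Z^2X^2+\gamma X^2Y^2=0,\qquad\alpha+\beta+\gamma=0,\quad\alpha\beta\gamma\ne0,\]
are irreducible, being Cremona transforms of smooth conics. They pass through the four points and are singular at the other three. So each meets our curve at least $3(m+2)+10(r-1)=3k+7r-4$ times. This exceeds $4(k-1+r)$, so the form vanishes on all of them.
\end{proof}

\begin{Cor}\label{cor:many}
For every $k$ and $k/3<r\le k-2$ we have $f(1^r,x_1,\dots,x_{k-r})=0$. Moreover $N_2=0$ for $k=4,5$, and $N_3=0$ for $k=6$.
\end{Cor}
\begin{proof}
For the first claim take the classes $\{0\}$, $\{y_0\}$, $\{y_1,y_3,\dots\}$, $\{y_2,y_4,\dots\}$ and the coefficient of $\tau^{k-1}t_0^r$. For $(k,r)=(4,2)$ take four singletons to get $p=0$.

In the other two cases $m=3$, and the proposition shows that $p$ is divisible by $(t_0-t_2)(t_1-t_3)(t_0-t_3)$. This forces $p=0$ if $r=2$. If $r=3$ it does so too, because $p(0,0,1,1)=0$ by Lemma~\ref{lem:line}.
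\end{proof}

\section{Identities with two arguments equal to 1}
In this section $k=6$, $r=2$ and $m=4$, and we use that $N_3=0$. Put
\[A_i(x_1,\dots,x_4)=f(x_1,\dots,x_i,1,1,x_{i+1},\dots,x_4),\qquad0\le i\le4.\]
This is the coefficient of $t_i^2$ in $p$. By Lemma~\ref{lem:line}, the quadric $p$ on $\mathbb P^3$ vanishes at the five points with $J\le1$. No four of them are collinear, so they impose independent conditions. The five products below vanish at these points and are linearly independent. Hence
\begin{equation}\label{eq:quadric}
p=\sum_{i\in\mathbb Z/5}A_i\,(t_i-t_{i+2})(t_i-t_{i+3}).
\end{equation}
We view $A_i$ as a function of $(\infty,0,y_0,\dots,y_4)\in\Mf_{0,7}$. By inversion it is invariant under $(0\,\infty)$.

\begin{Lem}\label{lem:reflect}
Up to sign, $A_0$ is invariant under $(0\,y_0)(y_1\,y_4)(y_2\,y_3)$, and $A_2$ is invariant under $(0\,y_2)(y_0\,y_1)(y_3\,y_4)$.
\end{Lem}
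\begin{proof}
Consider the plane septics $P_1=P(\tau,t,1,0,1,0)$ and $P_2=P(\tau,0,1,t,0,1)$. Lemma~\ref{lem:cube} gives the following lower bounds for their multiplicities. The last three columns are points at infinity.
\[\begin{array}{c|cccc|ccc}
(\tau,t)&(0,0)&(1,1)&(0,1)&(1,0)&(1:0)&(0:1)&(1:1)\\ \hline
P_1&3&3&3&4&2&2&2\\
P_2&3&3&3&3&2&2&3
\end{array}\]
On each of the five lines of $D=\tau(\tau-1)t(t-1)(\tau-t)$ the multiplicities add up to more than 7. So $D$ divides both septics. The conic $P_1/D$ is singular at $(1,0)$ and passes through $(0,1)$ and $(1:1)$. The conic $P_2/D$ is singular at $(1:1)$ and passes through $(0,1)$ and $(1,0)$. Therefore
\begin{equation}\label{eq:septic}
P_1=A_0\,D\cdot(\tau+t-1)(\tau-t-1),\qquad P_2=A_2\,D\cdot(\tau-t+1)(\tau-t-1).
\end{equation}
The coefficients of $\tau^2t^5$ give
\[\Co(0^3,y_0^6,y_1,y_2,y_3,y_4)=A_0,\qquad\Co(0^3,y_0,y_1,y_2^6,y_3,y_4)=-A_2.\]
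Now reverse these correlators.
\end{proof}

\begin{Lem}\label{lem:double}
Normalize $y_3=1$, and put $E=\frac{y_1-y_0}{y_1-y_2}$ and $G=\frac{y_2-1}{y_0-1}$. With signs independent of the variables,
\begin{align}
\pm A_0(x)&=A_3\Bigl(E,G,\rho y_0,\frac1{1-x_4}\Bigr)-A_3\Bigl(E,\frac{y_2}{y_0},\rho y_2,\frac1{1-x_4}\Bigr),\label{eq:A}\\
\pm A_0(x)&=A_3(E,G,\sigma y_0,\theta x_4)\pm A_0(\sigma x_1,\theta x_2,\sigma x_3,\theta x_4).\label{eq:B}
\end{align}
\end{Lem}
\begin{proof}
For $\{z,z'\}=\{0,\infty\}$ take the 14-gon
\[w_z=(y_0,\infty,y_0,y_1,y_2,y_3,y_4,\ z,z',z,z',z,z',z).\]
By Lemma~\ref{lem:cube}, $\pm Q(w_0)$ is the coefficient of $(\tau-1)^3t$ in the expansion of $P_1$ at $(1,0)$, and $\pm Q(w_\infty)$ is the coefficient of $\tau^2t$ at $(0,0)$. By \eqref{eq:septic} both are $\pm A_0$.

We now compute $Q(w_z)$ by Lemma~\ref{lem:ones}. Call the first seven letters the path, and denote its second vertex by $I$. A quadrangle with exactly three vertices on the zigzag is discarded unless it is $(0,\infty,0,I)$. In that case the first $y_0$ lies in a quadrangle whose other vertices are in $\{0,\infty\}$, so the term is discarded anyway. Counting the edges of the path and of the zigzag then shows that there are as many quadrangles inside the zigzag as there are caps. Since $N_3=0$, we may assume there are at most two caps. A step containing $I$ is discarded. Two cases remain.

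If $I$ lies in a single quadrangle, that quadrangle must be $(y_0,\infty,y_0,\infty)$. So $z=\infty$, and there is no other cap. We get a chain of four steps with labels $\sigma x_1,\theta x_2,\sigma x_3,\theta x_4$ and alternating weights, with a vertex labeled 1 attached to the first step. Its value is $\pm\partial p/\partial s_1$ at alternating weights, which is $\pm A_0$ of these labels by \eqref{eq:quadric}.

Otherwise $I$ lies in both caps, and their common side must join $I$ to $y_2$. One cap is $(I,y_0,y_1,y_2)$, with label $E$. The other is $(y_0,I,y_2,y_3)$, with label $G$, or, for $z=0$ only, $(y_0,I,y_2,0)$, with label $y_2/y_0$. It is followed by the step on $y_0,y_3$ or on $y_2,y_3$ respectively, and then by the step on $y_3,y_4$. The tree is a path, with two edges pointing towards $E$ in the first case and one in the second. The weights are $(0,0,-1,1)$, where $p$ takes the value $A_3$. This gives the remaining terms.
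\end{proof}

\begin{Prop}\label{prop:two}
For $k=6$ we have $N_2=0$.
\end{Prop}
\begin{proof}
In \eqref{eq:A} replace $(y_0,y_1,y_2,y_4)$ by $(1-y_2,1-y_1,1-y_0,1-y_4)$. This exchanges the two quadruples of arguments and inverts every entry, so the right side changes sign. Hence $A_0$ changes sign under $\mu=(0\,y_3)(y_0\,y_2)$.

Suppose $A_0\ne0$. Then the group generated by $(0\,\infty)$, $\mu$ and $\pi=(0\,y_0)(y_1\,y_4)(y_2\,y_3)$ acts on $A_0$ by a character with values $\pm1$. The group contains $\kappa=((0\,\infty)\mu)^3=(y_0\,y_2)$. Since $\mu=\pi\kappa\pi\kappa$, the character is $+1$ on $\mu$, a contradiction. So $A_0=0$.

The arguments of $A_3$ in \eqref{eq:B} are independent variables, so $A_3=0$. Reversal of the arguments, which is \eqref{eq:root} with $i=k$, gives $A_1=A_4=0$.

Thus $p=-A_2(s_1+s_2)(s_3+s_4)$. Shuffling $x_1$ with $(x_2,x_3,x_4)$ shows that $A_2$ is antisymmetric in $x_1,x_2$. In other words, $A_2$ changes sign when $y_1$ alone is moved by the involution of $\mathbb P^1$ that exchanges $0$ with $\infty$ and $y_0$ with $y_2$. By Lemma~\ref{lem:reflect} and inversion, $A_2$ is invariant under the 3-cycle $(0\,\infty\,y_2)$. So it changes sign when $y_1$ is moved by any of the three involutions that exchange $0,\infty,y_0,y_2$ in pairs. Their product is the identity, so $A_2=0$.
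\end{proof}

\section{Identities with one argument equal to 1}
In this section $4\le k\le6$, $r=1$ and $m=k-1$, and we use that $N_2=0$. By Lemma~\ref{lem:line} the linear form $p$ vanishes at alternating weights, so $p=\sum_{i<m}n_i(s_i+s_{i+1})$. We have to show that
\[h(x_1,\dots,x_m):=n_1=-f(1,x_1,\dots,x_m)\]
vanishes. We call a formal combination $T$ of tuples $(x_3,\dots,x_m)$ a \emph{tail}, and put
\[H_T(u,v)=h(u/v,v,T),\qquad S(x_1,x_2,T)=h(x_1,x_2,T)+h(x_2,x_1,T).\]

Lemma~\ref{lem:line} gives $Q(W'_{0,\infty})=(-1)^kQ(W'_{\infty,\infty})=\pm h$. The map $y\mapsto1/y$ exchanges $0$ and $\infty$ and multiplies $h$ by $(-1)^k$. It follows that
\begin{equation}\label{eq:indep}
Q(W'_{z,0})=Q(W'_{z,\infty})\qquad(z=0,\infty).
\end{equation}
By \eqref{eq:WI}, for every tail $T$ and both $z$, the expression
\begin{equation}\label{eq:indeph}
h([u,I,v,z],b_z(v),T)-h([u,I,v,1],b_z(u),T)
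\end{equation}
therefore does not depend on $I\in\{0,\infty\}$. Its first term vanishes for $I=z$. Taking $z=0$ we get
\begin{gather}
H_T(u,v)=\pm H_{T'}(\rho v,\rho u),\label{eq:closure}\\
H_T(a,b)+H_T(b,c)=H_T(a,c)\qquad\text{if }a(1-b)=b(1-c).\label{eq:three}
\end{gather}
Here $T'$ is obtained from $T$ by a fixed anharmonic substitution in each entry, and $(a,b,c)=((v-1)/u,\rho v,\rho u)$.

\begin{Lem}\label{lem:kill}
Let $\mathcal T$ be a space of tails stable under anharmonic substitutions in each entry. Suppose that $S(x_1,x_2,T)$ is invariant under $x_1\mapsto\rho x_1$ for all $T\in\mathcal T$. Then $H_T=0$ for all $T\in\mathcal T$.
\end{Lem}
\begin{proof}
By \eqref{eq:closure} and inversion, the space of the functions $H=H_T$ is stable under $u\leftrightarrow v$ and under the diagonal anharmonic group $\mathfrak S_3$. If $(a,b,c)$ satisfies the condition in \eqref{eq:three}, so does $(\rho b,\rho c,\rho a)$. Hence also $H(b,c)+H(c,a)=H(b,a)$. Adding this to \eqref{eq:three} shows that a symmetric $H$ vanishes. So every $H$ is antisymmetric.

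Write $H(u,v\mid w,a,b)$ for $H$ as a function on the orderings of five generic points, with $(w,a,b)$ in the roles of $(1,0,\infty)$. Then
\[S=H(u,v\mid w,a,b)+H(w,v\mid u,b,a).\]
By hypothesis and symmetry, $S$ is invariant under $\rho$ in each of $x_1,x_2$, and so under the 3-cycle $(v\,a\,b)$. We may assume that $H$ lies in an irreducible representation of $\mathfrak S_3$, which permutes $w,a,b$. Let $\sgn$ be the sign of the ordering.

If the representation is not the sign representation, it is generated by a function $H(u,v\mid w)$ symmetric in $a,b$. Then $S=S_{uw}$ depends only on the set $\{u,w\}$, and $H(u,v\mid w)=S_{uw}+H(v,w\mid u)$. Iterating gives $S_{uv}+S_{vw}+S_{wu}=0$ for all ten triples, which forces $S=0$. So $H$ is alternating in $u,v,w$. In the trivial representation $H$ does not depend on $w$, so $H=0$. In the two-dimensional representation the sum over the three choices of $w$ vanishes, so $H=\sgn\cdot(e_a-e_b)$ for some function $e$ on the five points. The function $S$ attached to $H(u,v\mid a)-H(u,v\mid b)$ is then $2\sgn\cdot(e_a+e_b-e_u-e_w)$. Its invariance under $(v\,a\,b)$ makes $e$ constant, so again $H=0$.

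In the sign representation $H=\sgn\cdot H'_{uv}$ with $H'_{uv}=H'_{vu}$, and $H'_{uv}+H'_{wv}$ does not depend on $v$. For fixed $v,v'$, any two of the three differences $H'_{uv}-H'_{uv'}$ add up to 0, so all vanish. Thus $H'$ is constant and $H$ is alternating in all five points.

Put $M(\alpha,\beta,\gamma)=H(-\alpha/\beta,1+\gamma/\beta)$. This is the value of $H$ at $\infty$ and the vertices of a quadrangle with consecutive sides $\alpha,\beta,\gamma,\delta=-\alpha-\beta-\gamma$. Hence
\[M(\alpha,\beta,\gamma)=M(\gamma,\beta,\alpha)=-M(\beta,\gamma,\delta).\]
In \eqref{eq:three} take $(a,b,c)=(-\beta/\alpha,\ \beta/(\beta+\gamma),\ 1+\gamma/\alpha)$, and apply $x\mapsto1/x$, $\theta$ and $\sigma$ to the three terms respectively. This gives
\[M(\alpha,\beta,\gamma)+M(\beta,\gamma,\alpha)+M(\gamma,\alpha,\beta)=0.\]
The same relation for $(\beta,\gamma,\delta)$ reads $-M(\alpha,\beta,\gamma)+M(\gamma,\alpha,\beta)-M(\beta,\gamma,\alpha)=0$. So $M=0$.
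\end{proof}

Let $K_i$ be the operator that replaces the $i$-th argument $x$ of a function by $[\sigma x]-[\theta x]$. Its kernel consists of the functions invariant under $\rho$ in that argument.

\begin{Lem}\label{lem:leaf}
If $\varphi$ is the coefficient of $s_j$ in $p$ with $j\ge4$, then $K_1\varphi$ is antisymmetric in $x_1,x_2$.
\end{Lem}
\begin{proof}
Insert $\infty$ between $y_{j-1}$ and $y_j$, where $4\le j\le m$. Then $Q(W_0)=\pm(n_{j-1}-n_j)$, with $n_m=0$. These functions span the same space as the coefficients in question, so we may take $\varphi=Q(W_0)$.

The right side of \eqref{eq:R} does not depend on $I$, by \eqref{eq:indep}. The difference $\Lambda_z(a,b\mid1)-\Lambda_z(a,b\mid0)$ has the form $h(a,b,T)$, and by \eqref{eq:indeph} its contribution to \eqref{eq:R} does not depend on $I$ either. So $R_\infty=R_0$ in \eqref{eq:RI}, that is,
\[K_1\varphi=Z(a,u)-Z(a/u,u).\]
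Exchanging $x_1$ and $x_2$ fixes $u$ and replaces $a$ by $u/a$. This changes the sign of the right side.
\end{proof}

\begin{Lem}\label{lem:sym}
If $m=3$, then $S=0$. If $m=4$ or $5$, then $S$ is symmetric in $x_1,x_2,x_4$.
\end{Lem}
\begin{proof}
Put
\[B_j(x_1,\dots,x_j;T)=\sum_{i\le j}h\bigl(x_i,(x_{i-1},\dots,x_1)\shuffle(x_{i+1},\dots,x_j),T\bigr).\]
Computing the coefficient of $s_i$ in $p$ with $x_i$ as the root shows that $B_m$ is the value of $p$ at $s=(1,-1,1,\dots)$. So $B_m=0$. Also $B_2=S$ and
\[B_j(x_1,\dots,x_j;T)=B_{j-1}(x_1,\dots,x_{j-1};x_j,T)+B_{j-1}(x_2,\dots,x_j;x_1,T).\]
For odd $j$, the equation $B_j=0$ says that $B_{j-1}$ changes sign under a cycle of odd order, and so $B_{j-1}=0$. This settles $m=3$ and gives $B_4=0$ for $m=4,5$.

Fix the first four arguments $\{a,b,c,d\}$ as a set, and write $S_{cd}=S(a,b,c,d,\dots)$. Then $B_3(a,b,c;d,\dots)=S_{ad}+S_{cd}=:C_{bd}$, and $B_4=0$ says that $C_{bd}=-C_{ca}$ for every ordering. Hence $C$ is symmetric, and
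\[2S_{cd}=C_{ad}+C_{bd}-C_{cd}=-C_{ca}-C_{cb}-C_{cd}.\]
This is symmetric in $a,b,d$.
\end{proof}

\begin{Prop}\label{prop:one}
For $4\le k\le6$ we have $N_1=0$.
\end{Prop}
\begin{proof}
For $m=3$ combine Lemmas~\ref{lem:kill} and~\ref{lem:sym}. For $m=4,5$ we use the fact that a function vanishes if it is symmetric in one pair of variables and antisymmetric in an overlapping pair.

Let $m=5$. The element $h(x_1,\dots,x_5)$ is the coefficient of the weight of $x_1$ for a tree with a leaf $x_5$ attached to $x_4$. Taking this leaf as the root, Lemma~\ref{lem:leaf} shows that $K_5S$ is antisymmetric in $x_4,x_5$. It is symmetric in $x_2,x_4$, so $K_5S=0$.

Likewise $h(x_1,x_2,x_3,x_4\shuffle x_5)$ comes from a tree with a leaf $x_4$ attached to $x_3$. With this leaf as the root, every ordering starts with $x_4,x_3$ and has $x_1$ in position 4 or 5. By Lemma~\ref{lem:leaf} and $K_5S=0$, the function $K_4S$ is antisymmetric in $x_3,x_4$. For $m=4$ this follows from Lemma~\ref{lem:leaf} directly.

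Now $K_2K_4S$ is antisymmetric in $x_3,x_4$ and symmetric in $x_2,x_4$, so it vanishes. Lemma~\ref{lem:kill} therefore applies to the span of the tails with $[x_4]-[\rho x_4]$ in place of $x_4$. So $h$, and hence $S$, is invariant under $x_4\mapsto\rho x_4$. By Lemma~\ref{lem:sym}, $S$ is also invariant under $x_1\mapsto\rho x_1$. Applying Lemma~\ref{lem:kill} to all tails gives $h=0$, and $N_1=0$ follows from \eqref{eq:root}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Propositions~\ref{prop:one} and~\ref{prop:generic} give the five term relation in each argument. By (B), $f$ then induces a surjection $\operatorname{CoLie}_k(\Lc_2)\to V$ whose composite with $\overline\Delta^{[k-1]}$ is $\pm$ the identity.
\end{proof}

\begin{Cor}
A linear combination of multiple polylogarithms of weight 12 has depth at most 5, modulo products, if and only if it is annihilated by $\overline\Delta^{[5]}$.
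\end{Cor}

\begin{Rem}
We have not proved Theorem~\ref{thm:main} for $k\ge7$. Proposition~\ref{prop:generic} and Proposition~\ref{prop:pencil} hold in all even weights, but two other steps are special to $k\le6$. For $k=7$ the multiplicities no longer determine the analogue of $P_1$ up to a scalar, so the first symmetry in Lemma~\ref{lem:reflect} is not available. For $m\ge6$ the relation $B_m=0$ no longer forces the symmetry in Lemma~\ref{lem:sym}.
\end{Rem}

\end{document}
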